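\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\bQ{{\mathbb Q}}
\def\sC{{\mathcal C}}
\def\cI{{\mathcal I}}
\def\cF{{\mathcal F}}
\def\sF{{\mathsf F}}
\def\sK{{\mathsf K}}
\def\sS{{\mathsf S}}
\def\one{{\mathbf 1}}
\def\fs{{\mathfrak s}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{Shake genus does not bound slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $0$-trace of a knot is the $4$-manifold obtained by attaching a $0$-framed $2$-handle to the $4$-ball along the knot. Piccirillo found knots of slice genus one and two with diffeomorphic $0$-traces. We determine all the sets of slice genera that can occur among knots with a common $0$-trace: they are $\{0\}$ and the finite sets of positive integers. In particular, for all $1\le g\le m$ there are topologically slice knots of $0$-shake genus $g$ and slice genus $m$. As corollaries, Rasmussen's invariant is unbounded on knots of $0$-shake genus one, and bijective satellite operators fixing the unknot's concordance class can change the slice genus from any positive value to any other. The main tool is an estimate for the Rasmussen invariant of twisted cables whose error is independent of the number of strands.
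\end{abstract}

\maketitle

\section{Introduction}

Attaching an $n$-framed $2$-handle to $B^4$ along a knot $K$ produces the \emph{$n$-trace} $X_n(K)$. The least genus of a smoothly embedded surface generating $H_2(X_n(K))$ is the \emph{$n$-shake genus} $g^n_{sh}(K)$. A surface in $B^4$ bounded by $K$ can be closed up with the core of the handle, so $g^n_{sh}(K)$ is at most the slice genus $g_4(K)$. This paper asks how much of $g_4(K)$ the $0$-trace remembers.

For $n\neq0$ the two genera have long been known to differ \cite{Akb77,Lic79}, and they can be arbitrarily far apart \cite{CR16}. The case $n=0$ is more rigid. Miller and Piccirillo found non-concordant knots with diffeomorphic $0$-traces \cite{MP18}. Piccirillo then found infinitely many such pairs with slice genera $1$ and $2$, and so obtained the first knots with $g^0_{sh}<g_4$ \cite{Pic19}. Her lower bound comes from a computer calculation of Rasmussen's invariant $s$ for one knot. We know of no earlier example in which $g_4-g^0_{sh}$ exceeds one.

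There are two obstacles to widening the gap. First, the usual lower bounds for $g_4$ are determined, or nearly determined, by the $0$-trace. This is clear for signatures, and Hayden, Mark and Piccirillo showed that the Heegaard Floer invariant $\nu$ is a $0$-trace invariant, so that $\tau$ varies by at most one on a given trace \cite{HMP21}. Second, $g^0_{sh}$ is not known to be subadditive, so one cannot simply take connected sums of the known examples.

The $0$-trace does place two restrictions on the slice genus. A knot is slice if and only if its $0$-trace embeds in $S^4$, so sliceness is a trace invariant (see \cite{KM78,MP18}). Also, the boundary of the trace determines the Seifert genus \cite{Gab87}, so only finitely many slice genera occur on one trace. We show that there are no other restrictions.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a nonempty set of non-negative integers. There are knots $K_i$, $i\in\Gamma$, with diffeomorphic $0$-traces and $g_4(K_i)=i$ if and only if $\Gamma=\{0\}$ or $\Gamma$ is a finite set of positive integers. Each such $\Gamma$ is realized on infinitely many pairwise non-diffeomorphic traces.
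\end{thm}

The case $\Gamma=\{1,2\}$ is the main theorem of \cite{Pic19}. We deduce Theorem \ref{thm:main} from a statement in which a concordance class is prescribed.

\begin{thm}\label{thm:class}
Let $J$ be a knot whose maximal Thurston--Bennequin number is non-negative, and let $m\ge g_4(J)$. There are infinitely many pairwise non-diffeomorphic $4$-manifolds, each of which is the $0$-trace of
\begin{enumerate}
\item a knot concordant to $J$,
\item a knot of slice genus $i$, for every $i$ with $g_4(J)\le i\le m$, and
\item a knot with $s\ge 2m$.
\end{enumerate}
If $J$ is topologically slice then so are all of these knots.
\end{thm}

\begin{cor}\label{cor:shake}
For all $1\le g\le m$ there are infinitely many topologically slice knots $K$ with $g^0_{sh}(K)=g$ and $g_4(K)=m$.
\end{cor}

\begin{cor}\label{cor:s}
Rasmussen's invariant is unbounded on the knots of $0$-shake genus one.
\end{cor}

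Corollary \ref{cor:shake} realizes every pair $(g^0_{sh},g_4)$ with $g^0_{sh}\ge1$. We do not decide whether a knot of $0$-shake genus zero must be slice \cite[Problem 1.41]{Kir97}. By the first restriction above, a counterexample cannot share its trace with a slice knot, so our method does not reach that case.

Let $\sC$ be the smooth concordance group and $U$ the unknot. It is shown in \cite{Pic19} that a satellite operator can be bijective on $\sC$, fix the class of $U$, and lower the slice genus from $2$ to $1$. Here too the only restriction is the evident one.

\begin{cor}\label{cor:sat}
For any positive integers $g$ and $m$ there are a pattern $Q$ and a knot $K$ such that $Q(U)$ is slice, $Q$ induces a bijection of $\sC$, $g_4(K)=g$ and $g_4(Q(K))=m$.
\end{cor}

Our knots come from the three-component links of \cite{Pic19}, which are a reformulation of the dualizable patterns of Lickorish \cite{Lic79} and Brakes \cite{Bra80}. We build dualizable patterns $P$ such that $s(P(J))$ is large, for Legendrian reasons, when $J$ has large Thurston--Bennequin number, while $s(P(U))$ is small. (Stein handle diagrams and dualizable patterns were combined earlier in \cite{MPV20}.) The upper bound on $s(P(U))$ is the heart of the matter. It follows from the next theorem, in which $s$ denotes the Beliakova--Wehrli extension of Rasmussen's invariant to oriented links, over $\bQ$ \cite{Ras10,BW08}.

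\begin{thm}\label{thm:twist}
For every integer $j\ge1$ there is a positive integer $c_j$ with the following property. Let $L\cup B$ be an oriented link, with $L$ nonempty, that has a diagram with at most $a$ crossings in which the knot $B$ has no self-crossings. For $r\ge0$ let $L_{r,t}$ be obtained by replacing $B$ with $2r$ parallel copies in the framing $t$, half of them oriented each way. If $jt\ge a+c_j$ then
\[ s(L_{r,t})\le s(L)-2r+c_j. \]
\end{thm}

For $t$ large compared with the number of crossings of $L_{r,0}$, the equality $s(L_{r,t})=s(L)-2r$ follows from work of Manolescu, Marengon, Sarkar and Willis \cite{MMSW23}. Exact formulas of the same kind hold when all crossings have one sign, by work of Ren and Willis \cite{RW24}; see also Nahm \cite{Nah26}. What we need from Theorem \ref{thm:twist} is that $t$ may be an arbitrarily small fraction of $a$, at a cost which depends on neither $r$ nor $L$. The proof uses eigenmaps of the full twist in the sense of Elias and Hogancamp \cite{EH18}, whose existence we deduce from Ren's computation of $s$ for torus links \cite{Ren23}. It also uses a uniform bound on the torsion in the homology of these links, which is proved in the Appendix. No computer calculation is involved. One step is a pigeonhole argument, so our examples are located in an explicit finite list rather than singled out.

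Manifolds, maps and concordances are smooth unless we say otherwise, and knots and links are oriented. We write $\cong$ for orientation-preserving diffeomorphism, $\sim$ for concordance, and $-L$ for the reversed mirror image of $L$. For handle calculus see \cite{GS99}.

\section{Constructing knots with diffeomorphic traces}\label{sec:traces}

Let $R\subset S^3$ be an unknot with spanning disk $D_R$ and exterior $V$. Call a pair $(B,G)$ of disjoint knots in $V$ \emph{admissible} if they represent opposite generators of $H_1(V)$ and each, once the other is forgotten, can be isotoped in $V$ to meet $D_R$ transversely in one point.

Fix an admissible pair and an integer $t$. Given knots $J$ and $C$, tie them locally into $B$ and $G$ respectively. Let $X(J,C)$ be the $4$-manifold with a $1$-handle represented by the dotted circle $R$, and $2$-handles along $B\#J$ and $G\#C$ with framings $t$ and $-t-2\lk(B,G)$. Its intersection form is zero. The following is the argument of \cite[Theorem 2.1]{Pic19}.

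\begin{lem}\label{lem:dual}
There are winding number one patterns $P$ and $P^*$, depending only on $(B,G)$ and $t$, such that for all knots $J$ and $C$
\[ X_0\big(P(J)\#C\big)\cong X(J,C)\cong X_0\big(P^*(C)\#J\big). \]
\end{lem}

\begin{proof}
Isotope the diagram so that $B\#J$ meets $D_R$ once. Slide $G\#C$ over it at each point of $G\cap D_R$, and cancel $B\#J$ against the $1$-handle. What remains is the $0$-trace of a knot, in which $C$ is still a local summand. To identify the other summand, regard $B$ and $G$ as knots in $S^1\times S^2$. By the light bulb trick the exterior $V_B$ of $B$ is a solid torus. Surgery on $B\#J$ glues the exterior of $J$ to $V_B$, matching the meridians of $J$ and $B$, and matching the longitude of $J$ with the framing $t$. So the other summand is the satellite $P(J)$ with pattern $P=(G\subset V_B)$. Exchanging $B$ and $G$ gives $P^*$.
\end{proof}

The pattern $P$ is dualizable, with dual $P^*$. We now construct the pairs we will use. Identify the interior of $V$ with the jet space $J^1(S^1)$, so that the product framing of the core is its Seifert framing. Fronts in $J^1(S^1)$ are then fronts in standard form for the Stein fillable contact structure on $S^1\times S^2$ \cite{Gom98}. The Thurston--Bennequin number $\tb$ of an oriented link is the writhe of its front minus the number of right cusps.

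\begin{prop}\label{prop:links}
There is a positive integer $\kappa$ such that for every $n\ge1$ there is an admissible pair $(B,G)$, with $B$ the core of $V$, having the following properties.
\begin{enumerate}
\item Regarded as a link in $S^3$, $B\cup G$ has a diagram with at most $\kappa n$ crossings in which $B$ has no self-crossings, and $s(B\cup G)\le1$.
\item In $V$, the link $B\cup G$ has a Legendrian representative with $B$ horizontal and $\tb(B\cup G)=2n$.
\item There are admissible pairs $(B,G_l)$, $0\le l\le n$, with $G_0=G$, such that $G_{l+1}$ is obtained from $G_l$ by changing a positive self-crossing, and $G_n$ is concordant in $V\smallsetminus B$ to a reversed parallel copy of $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B^-$ be a reversed parallel copy of the core $B$, so that $B\cup B^-$ is an unlink in $S^3$. We first build a link with property (1) out of $n$ copies of one tangle. We then reroute some bands around $V$, without changing the link in $S^3$, to obtain (2).

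\smallskip\noindent\emph{The block.} Take a cylinder $I\times D^2\subset V$ which meets $B\cup B^-$ in two straight strands. Choose a small ball $\Omega$ in it, centered on $B$ and missing $B^-$. Let $W\subset\Omega$ be the Whitehead double of a meridian of $B$, with a positive clasp and one negative full twist. Thus $W$ is a right-handed trefoil. Join $W$ to $B^-$ by a band $b$ whose core leaves one of the two parallel strands of $W$, runs radially towards $B$, follows $B$ out of $\Omega$, and then crosses straight to $B^-$.

Suppose for the moment that we join $B$ to $B^-$ by a cap at each end of the cylinder. They become one unknot $O$, which we may view as a small circle around the two parallel strands of $W$. Sliding the foot of $b$ over a cap and back along $B$ turns $b$ into a short band from one of these strands to $O$. With suitable twisting, surgery on this band makes that strand travel once around the other. It therefore adds a full twist to the two strands, whose sign depends on the relative orientation of $W$ and $O$. Choose the twisting of $b$ and the orientation of $W$ so that this cancels the negative twist of $W$. The result is then an untwisted double of the unknot, which is unknotted.

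The \emph{block} is the two-string tangle obtained from $B\cup B^-\cup W$ in the cylinder by surgery on $b$. We have just arranged that capping the block at one end gives a trivial arc.

Place $n$ copies of the block in a row around $V$, with data $\Omega_i$, $W_i$, $b_i$, and call the resulting link $B\cup G'$. Since $B$ is straight in each block, $B\cup G'$ has a diagram in $S^3$ as in (1), where $\kappa$ is the number of crossings in a diagram of the block. An oriented band from $B$ to $G'$, placed between two blocks, produces the row of blocks capped at both ends. This is the unknot. The cobordism inequality \cite{BW08} gives $s(B\cup G')\le1$.

\smallskip\noindent\emph{Legendrian bands.} Make $B$ and $B^-$ horizontal. Realize each $W_i$ as the Legendrian Whitehead double of a meridian with $\tb=-1$, so that $\tb(W_i)=1$. All linking numbers vanish, so the link $B\cup B^-\cup W_1\cup\dots\cup W_n$ has $\tb=n$.

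Recall how to perform a band surgery on a front. Create cusps by Legendrian Reidemeister moves, so that the core of the band runs from a right cusp to a left cusp with compatible orientations, and approximate the core by a Legendrian arc $\delta$. Pull the first cusp along $\delta$, which is a Legendrian isotopy, and replace the two facing cusps by two horizontal strands. This raises $\tb$ by one. Smoothly it is surgery on a band with core $\delta$, twisted according to the contact framing of $\delta$. Applied to $b_i$, it yields a band which differs from $b_i$ by some number of full twists.

We can correct the twisting in either direction. Stabilizing $\delta$ lowers its contact framing by one. To raise it, let $\omega\subset J^1(S^1)$ be the Legendrian Whitehead pattern, whose front consists of two oppositely oriented horizontal strands and a positive clasp. It has $\tb(\omega)=1$, so Legendrian connected sum with $\omega$ raises the contact framing of $\delta$ by two. On the other hand, $\omega$ is unknotted in $S^3$. Place as many copies of $\omega$ as are needed in thin parallel solid tori, away from the rest of the picture. After $R$ is erased they lie in disjoint balls which miss the link, the bands and the $\Omega_i$. Connect each copy to its arc $\delta$, at a point outside the $\Omega_i$, along a path in $V$ which misses the $\Omega_i$ and the other balls and enters its own ball once. These connected sums do not change the isotopy classes of the arcs in $S^3$.

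We can therefore choose Legendrian bands which, once $R$ is erased, are isotopic to the $b_i$ with the correct twisting. Let $G$ be the result of surgery on them. Then $B\cup G$ is isotopic to $B\cup G'$ in $S^3$, and $\tb(B\cup G)=n+n$. This proves (1) and (2).

\smallskip\noindent\emph{Admissibility and (3).} The knot $G$ meets each $\Omega_i$ in a single arc. If $B$ is forgotten, then $\Omega_i$ can be shrunk and dragged back along its band. So $G$ is isotopic in $V$ to $B^-$ with local knots tied in it, and $(B,G)$ is admissible. This reasoning is unaffected by crossing changes inside the $\Omega_i$. Let $G_l$ be obtained by changing one clasp crossing in each of $W_1,\dots,W_l$. After all $n$ changes the $W_i$ bound disjoint disks in the complement of $B\cup B^-$. Hence $G_n$ is ribbon concordant to $B^-$ in $V\smallsetminus B$.
\end{proof}

From now on $P$ denotes the pattern that Lemma \ref{lem:dual} assigns to the pair of Proposition \ref{prop:links} and the framing $t$. It depends on $n$ and $t$.

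\begin{prop}\label{prop:lower}
If $J$ has a Legendrian representative with $\tb=t$, then $s(P(J))\ge 2n+t+1$.
\end{prop}

\begin{proof}
The Legendrian connected sum $B\#J$ has $\tb=t+1$, so the $t$-framed handle along it is a Stein handle. It cancels the $1$-handle, and the resulting contact structure on $S^3$ is fillable, hence standard \cite{Eli92}. In this $S^3$ the knot $G$ is a Legendrian representative of $P(J)$. Attach a $2$-handle along it with the contact framing. The generator of second homology then has square $\tb(P(J))$. Computed before the cancellation, the same square is $\tb\big((B\#J)\cup G\big)-1=2n+t$. The proposition follows from the inequality $s\ge\tb+1$ \cite{Pla06,Shu07}.
\end{proof}

\section{Rasmussen's invariant calculations}\label{sec:s}

\subsection{Conventions}

We use Lee's deformation of Khovanov homology \cite{Lee05} over $\Lambda=\bQ[h]$, with Frobenius algebra $\Lambda[y]/(y^2-h^2)$. Both $h$ and $y$ have quantum degree $-2$, and differentials raise homological degree. Write $H^d(L)$ for the homology of an oriented link in homological degree $d$. It is a finitely generated graded $\Lambda$-module.

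After $h$ is inverted, $H^*(L)$ is free on canonical generators $\fs_o$, one for each orientation $o$ of $L$ \cite{Lee05,Ras10}. Multiplication by $y$ at a point of the diagram (a \emph{dot}) acts on $\fs_o$ by $\pm h$. The sign records the direction of $o$ at that point relative to the checkerboard coloring. Say that a class \emph{detects} $o$ if its coefficient on $\fs_o$ is nonzero.

\begin{lem}\label{lem:detect}
The largest quantum degree of a homogeneous class in $H^0(-L)$ which detects the given orientation is $1-s(L)$.
\end{lem}

\begin{proof}
By definition $s(L)-1$ is the filtration degree of $\fs_o$ at $h=1$. Equivalently, it is the largest degree of a homogeneous class $v\in H^0(L)$ which is a nonzero multiple of $\fs_o$ after inverting $h$. The complexes of $L$ and $-L$ are dual, and so are their canonical bases, up to scalars and an overall reversal of orientations. (The reversal is harmless because of the symmetry $y\mapsto-y$.) Thus $z\in H^0(-L)$ detects the orientation exactly when $\langle z,v\rangle\neq0$. In that case $\deg z+\deg v\le0$. Since $v$ is not divisible by $h$ modulo torsion, the universal coefficient theorem provides a homogeneous $z$ with $\langle z,v\rangle=1$.
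\end{proof}

For tangles we work with bounded complexes in Bar-Natan's category of flat tangles and dotted cobordisms \cite{BN05}. Let $N$ be even and orient $N$ strands alternately. This induces an orientation on the arcs of every flat $(N,N)$-tangle. We write $\otimes$ for stacking, $\one$ for the identity tangle, and $\widehat C$ for the closure of a complex $C$. Homotopy classes of maps from shifts of $\one$ to $C$ are the same as classes in $H^*(\widehat C)$, up to a quantum shift by $N$. Let $y_i$ be the dot on the $i$th strand, and put
\[ e=\sum_{i=1}^N(-1)^iy_i. \]
If an orientation $o$ has $p$ of the strands pointing one way and $q$ the other, then $e\,\fs_o=\pm(p-q)h\,\fs_o$.

The \emph{through-degree} of a flat tangle is the number of its arcs which join one side to the other. A circle-free flat tangle of through-degree $w$ factors as $Y_1\otimes Y_2$ through $w$ strands, where $Y_1$ has only cups and through strands, and $Y_2$ has only caps and through strands. Let $\cI_k$ be the class of complexes homotopy equivalent to one whose terms have through-degree at most $k$. Thus $\cI_{-2}$ consists of the contractible complexes. Each $\cI_k$ is closed under cones and under tensoring on either side with any complex.

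We will often simplify $D\otimes C$ one term of $C$ at a time. If $D\otimes C^i\simeq D_i$ for each $i$, then $D\otimes C$ is homotopy equivalent to a complex whose terms are those of the $D_i$, with the degrees in $D_i$ raised by $i$.

\subsection{The full twist}

Let $\sF=\sF_N$ be the complex of the left-handed full twist on $N$ alternately oriented strands. Cups slide through the twist, so $\sF_N\otimes Y_1\simeq Y_1\otimes\sF_w$ for $Y_1$ as above. Estimates like the next one go back to Rozansky \cite{Roz10}.

\begin{lem}\label{lem:degree}
For $t\ge1$, $\sF^{\otimes t}$ is homotopy equivalent to a complex in which every term of through-degree $w$ lies in homological degree at least $tw^2/2$.
\end{lem}

\begin{proof}
First let $t=1$. Allow $N$ to have either parity, and use the unnormalized cube of resolutions, which starts in degree $0$. We show by induction on $N$ that the terms of through-degree $w$ can be confined to degrees at least $\phi_N(w)=(w^2+N^2)/2-N$. This is clear for $N=1$.

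The twist on $N$ strands is the twist on $N-1$ strands followed by the braid in which the last strand travels once around the others. Apply this braid to a term $Y_1\otimes Y_2$ of through-degree $v$ for $N-1$ strands. Pulling the cups of $Y_1$ through takes $N-1-v$ Reidemeister II moves, each of which raises degrees by one. What remains is the cube of a braid with $2v$ crossings on $v+1$ strands. Its identity resolution lies in degree $2v$, and its other resolutions have through-degree at most $v-1$ and non-negative degree. The induction step now follows from
\[ \phi_{N-1}(v)+(N-1-v)=\phi_N(v-1),\qquad \phi_N(v-1)+2v=\phi_N(v+1). \]
For $N$ even, the alternately oriented twist has $N^2/2-N$ negative crossings. Normalizing therefore turns $\phi_N(w)$ into $w^2/2$.

For general $t$, use induction and the equivalence $\sF_N\otimes Y_1\otimes Y_2\simeq Y_1\otimes\sF_v\otimes Y_2$.
\end{proof}

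The closure of the twist is the mirror image of the torus link $T(N,N)$. Its generator $\fs_o$ lies in homological degree $(p-q)^2/2$. Ren \cite[Theorem 1.1]{Ren23} proved that for $u\ge1$
\begin{equation}\label{eq:ren}
s\big(T(N,uN)_{p,q}\big)=(|p-q|-1)(u|p-q|-1)-2\min(p,q),
\end{equation}
where the subscript records the numbers of components oriented each way.

\begin{lem}\label{lem:eigen}
For each even $k$ with $0\le k\le N$ there is a chain map $\alpha_k\colon\one\to\sF$, of homological degree $k^2/2$ and quantum degree $k^2/2+k$, such that $\Cone(\alpha_k)\otimes C\in\cI_{k-2}$ for every $C\in\cI_k$.
\end{lem}

\begin{proof}
Let $o$ be an orientation with $|p-q|=k$. By \eqref{eq:ren} and Lemma \ref{lem:detect}, $o$ is detected by a class of bidegree $(0,N+k-k^2)$ in the gradings determined by $o$. Passing to the alternating orientation adds $(k^2/2,3k^2/2)$. A generic linear combination of these classes has bidegree $(k^2/2,N+k^2/2+k)$ and detects every orientation with $|p-q|=k$. Let $\alpha_k$ be the corresponding chain map.

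It is enough to treat the case where $C=Y_1\otimes Y_2$ is a single flat tangle of through-degree exactly $k$. In the cube for $\sF_k$, the only term in the top degree $k^2/2$ is the identity tangle, with quantum shift $k^2/2+k$. All other terms have through-degree less than $k$. So the map
\[ \alpha_k\otimes Y_1\colon\ Y_1\longrightarrow\sF_N\otimes Y_1\simeq Y_1\otimes\sF_k \]
is given by a degree zero endomorphism of $Y_1$, that is, by a rational scalar. If the scalar is nonzero, Gaussian elimination finishes the proof.

Suppose it is zero, and let $\overline Y_1$ be the reflection of $Y_1$. Then $\alpha_k\otimes Y_1\otimes\overline Y_1$ is null-homotopic. By neck cutting, the composite $\one\to Y_1\otimes\overline Y_1\to\one$ of saddles equals $\prod(y_i+y_{i'})$, where $\{i,i'\}$ runs over the endpoints of the cups of $Y_1$. Hence this product annihilates the class of $\alpha_k$. Now orient $Y_1$ so that its $k$ through strands are parallel. The induced orientation $o$ of the $N$ strands has $|p-q|=k$, and each $y_i+y_{i'}$ acts on $\fs_o$ by $\pm2h$. Since $\alpha_k$ detects $o$, this is a contradiction.
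\end{proof}

The uniformity in Theorem \ref{thm:twist} comes from the following statement, which we prove in the Appendix.

\begin{prop}\label{prop:torsion}
For each $d\ge0$ there is an integer $\beta(d)\ge0$ such that $h^{\beta(d)}$ annihilates the torsion submodule of $H^d(\widehat{\sF_N})$ for every even $N$.
\end{prop}

After inverting $h$, the module $H^{k^2/2}(\widehat\sF)$ is spanned by generators on which $e^2=k^2h^2$. So $(e^2-k^2h^2)\alpha_k$ is a torsion class, and Proposition \ref{prop:torsion} gives
\begin{equation}\label{eq:kill}
\alpha_k\circ f_k\simeq0,\qquad\text{where } f_k=h^{\beta(k^2/2)}(e^2-k^2h^2).
\end{equation}
The degree of $f_k$ does not depend on $N$. If $k>0$, then $f_k$ acts by a nonzero scalar on the generator of the alternating orientation, where $e=0$.

\subsection{Twisted cables}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
Let $k$ run over $2,4,\dots,2j$, and set
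\[ d_j=1+\sum_k k^2/2,\qquad c_j=d_j+2\sum_k\big(\beta(k^2/2)+2\big). \]
We may assume that $N=2r$ is positive, and that the copies of $B$ are oriented alternately. If $N<2j$, omit the values $k>N$ in what follows.

Mirror the given diagram, replace $B$ by $N$ parallel strands, and place a box on these strands away from the crossings. For a complex $C$, let $\langle C\rangle$ be the complex of $\Lambda$-modules obtained by inserting $C$ in the box. Thus $\langle\sF^{\otimes u}\rangle$ computes the homology of $-L_{r,u}$.

\smallskip\noindent\emph{Step 1: many twists.} Perform $0$-surgery on a meridian of $B$. Then $L_{r,0}$ becomes a null-homologous link in $S^1\times S^2$. By \cite[Theorems 1.3 and 1.4]{MMSW23}, $s(L_{r,u})$ is constant for large $u$, and this constant depends only on the isotopy class of the link in $S^1\times S^2$. Sliding $L$ over the surgery curve changes any chosen crossing of $L$ with $B$, so we may split $L$ from the cable. By \eqref{eq:ren} and the formula $s(L_1\sqcup L_2)=s(L_1)+s(L_2)-1$, we get $s(L_{r,t+u})=s(L)-2r$ for large $u$. Fix such a $u\ge1$. Lemma \ref{lem:detect} provides a class
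\[ z\in H^0\langle\sF^{\otimes u}\otimes\sF^{\otimes t}\rangle,\qquad \deg z=1-s(L)+2r, \]
which detects the orientation. We will lift a multiple of $z$ along the degree zero map $\alpha_0^{\otimes u}\colon\one\to\sF^{\otimes u}$.

\smallskip\noindent\emph{Step 2: a vanishing statement.} Let $\sK_0=\Cone(\alpha_0^{\otimes u})$. For $k>0$, shift $\Cone(\alpha_k)$ so that its term $\one$ lies in degree zero, and call the result $\sK_k$. It comes with a projection $\sK_k\to\one$. Put
\[ \sK=\sK_0\otimes\sK_2\otimes\dots\otimes\sK_{2j}. \]
Applying Lemma \ref{lem:eigen} to the factors from right to left shows that $\sK\otimes Y$ is contractible whenever $Y$ has through-degree at most $2j$. By Lemma \ref{lem:degree}, we may take $\sK$ to be supported in degrees at least $-d_j$. We claim that
\begin{equation}\label{eq:vanish}
H^0\langle\sK\otimes\sF^{\otimes t}\rangle=0.
\end{equation}

Use the model for $\sF^{\otimes t}$ given by Lemma \ref{lem:degree}. Only its terms $Y$ of through-degree $w\ge2j+2$ contribute, and these lie in degrees at least $tw^2/2$. Every term $Y'$ of $\sK\otimes Y$ has through-degree at most $w$. Slide the cups of $Y'$ all the way around $B$ to the other side of the box. This is an isotopy of oriented links, and it leaves at most $w$ strands running along $B$. The new diagram has at most $aw$ crossings, so $\langle Y'\rangle$ has no homology below degree $-aw$. The contribution of $Y$ is therefore supported in degrees at least
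\[ \tfrac12tw^2-d_j-aw\ \ge\ (jt-a)w-d_j\ \ge\ c_jw-d_j\ >\ 0. \]
This proves \eqref{eq:vanish}.

\smallskip\noindent\emph{Step 3: lifting.} By \eqref{eq:kill}, each $f_k\colon\one\to\one$ factors up to homotopy through $\sK_k\to\one$. So the action of $f=f_2f_4\cdots f_{2j}$ on $\sK_0\otimes\one$ factors through $\sK$. By \eqref{eq:vanish}, $f$ acts as zero on the last term of the exact sequence
\[ H^0\langle\sF^{\otimes t}\rangle\longrightarrow H^0\langle\sF^{\otimes u}\otimes\sF^{\otimes t}\rangle\longrightarrow H^0\langle\sK_0\otimes\sF^{\otimes t}\rangle. \]
Hence $fz$ is the image of a homogeneous class $z'\in H^0(-L_{r,t})$, and $\deg z'\ge\deg z-c_j$.

The class $fz$ detects the orientation, since $f$ acts by a nonzero scalar on the corresponding generator. The first map in the sequence commutes with all dots placed outside the box, so it sends each $\fs_o$ to a multiple of $\fs_o$. Therefore $z'$ detects the orientation too. By Lemma \ref{lem:detect},
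\[ 1-s(L_{r,t})\ \ge\ 1-s(L)+2r-c_j.\qedhere \]
\end{proof}

\subsection{Proofs of the main results}

We return to the pattern $P$ of Section \ref{sec:traces}.

\begin{prop}\label{prop:upper}
If $t>0$ and $jt\ge2\kappa n+2t+c_j$, then $s(P(U))\le c_j+2$.
\end{prop}

\begin{proof}
Put $B\cup G$ in a position where $B$ meets $D_R$ once, and say that $G$ meets $D_R$ in $2r+1$ points. Let $M\subset S^3$ be the union of $G$ with $2r+1$ parallel copies of $B$ in the framing $t$, of which $r+1$ are oriented like $B$ and $r$ oppositely. The handle slides in the proof of Lemma \ref{lem:dual} exhibit $P(U)$ as the result of $2r+1$ oriented band surgeries on $M$. So $s(P(U))\le s(M)+2r+1$.

Let $B'$ be a push-off of $B$ in the framing $t$, and let $L=B\cup G$. Then $M=L_{r,t}$, where the component being cabled is $B'$. By Proposition \ref{prop:links}(1), $L\cup B'$ has a diagram with at most $2\kappa n+2t$ crossings in which $B'$ has no self-crossings, and $s(L)\le1$. Theorem \ref{thm:twist} gives $s(M)\le1-2r+c_j$.
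\end{proof}

Propositions \ref{prop:lower} and \ref{prop:upper} say that $s(P(\,\cdot\,))$ rises by about $2n$ between the unknot and a knot with $\tb=t$. Since $n/t$ can be made large, it must rise steeply somewhere along the way.

\begin{prop}\label{prop:jump}
Let $J$ have non-negative maximal Thurston--Bennequin number, and let $m\ge1$. There are $n$, $t$ and a knot $J_0$ such that
\[ s\big(P(J_0\#J)\big)-s\big(P(J_0)\big)\ge2m. \]
\end{prop}

\begin{proof}
Take $j=2\kappa(m+1)+3$, $t=c_j+m+1$ and $n=(m+1)t$. Then $jt=2\kappa n+3t$, so Proposition \ref{prop:upper} applies. After stabilizing, $J$ has a Legendrian representative with $\tb=0$, so $\#^{t+1}J$ has one with $\tb=t$. Together with Proposition \ref{prop:lower} this gives
\[ s\big(P(\#^{t+1}J)\big)-s\big(P(U)\big)\ \ge\ 2(m+1)t+t-c_j-1\ \ge\ 2m(t+1). \]
The left side is the sum of the $t+1$ differences $s(P(\#^{i+1}J))-s(P(\#^iJ))$, for $0\le i\le t$. One of them is at least $2m$.
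\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
The slice-Bennequin inequality gives $m\ge g_4(J)\ge1$. Choose $n$, $t$ and $J_0$ as in Proposition \ref{prop:jump}. For $0\le l\le n$, let $P_l$ and $P_l^*$ be the patterns associated to the framing $t$ and the pair $(B,G_l)$ of Proposition \ref{prop:links}(3). Put
\[ C_l=-P_l(J_0),\qquad K'_l=P_l(J_0\#J)\#C_l. \]

We first find the slice genera of these knots. Since $P_0=P$, we have $s(K'_0)\ge2m$, and so $g_4(K'_0)\ge m$. The pattern $P_n$ is concordant to the trivial pattern, so $K'_n\sim J$. The knot $K'_{l+1}$ is obtained from $K'_l$ by changing a positive crossing in the first summand and a negative crossing in the second. The trace of these changes is an immersed annulus with one double point of each sign, and tubing the double points together gives a cobordism of genus one. Thus $|g_4(K'_{l+1})-g_4(K'_l)|\le1$, and $g_4(K'_l)$ takes every value from $g_4(J)$ to $m$. If $J$ is topologically slice, then $P_l(J_0\#J)$ is topologically concordant to $P_l(J_0)$, so every $K'_l$ is topologically slice.

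It remains to find one trace on which all of their concordance classes occur. By Lemma \ref{lem:dual}, the knot $S_l=P_l^*(C_l)\#J_0$ has the same $0$-trace as the slice knot $P_l(J_0)\#C_l$. Hence $S_l$ is slice. Let $S$ be any slice knot, and set
\[ K=J\#S\#S_0\#\cdots\#S_n. \]
Then $K\sim J$. For each $l$ we can write $K=P_l^*(C_l)\#(J_0\#J\#S'_l)$, where $S'_l$ is the connected sum of $S$ and the $S_i$ with $i\neq l$. Lemma \ref{lem:dual} now gives
\[ X_0(K)\cong X_0\big(P_l(J_0\#J\#S'_l)\#C_l\big). \]
Since $S'_l$ is slice, the knot on the right is concordant to $K'_l$. So $X_0(K)$ has properties (1)--(3). Varying $S$ makes the Seifert genus of $K$ arbitrarily large, which gives infinitely many traces by \cite{Gab87}.
\end{proof}

For the remaining proofs let $D$ be the untwisted positive Whitehead double of the right-handed trefoil. It has Seifert genus one, it is topologically slice \cite{FQ90}, and it has a Legendrian representative with $\tb=1$ and rotation number $0$. Hence $J_g=\#^gD$ has a representative with $\tb=2g-1$ and rotation number $0$, and $g_4(J_g)=g$.

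\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity was explained in the introduction. The set $\{0\}$ is realized by slice knots of arbitrarily large Seifert genus. For a finite set $\Gamma$ of positive integers, apply Theorem \ref{thm:class} to $D$ with $m=\max\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:shake} and \ref{cor:s}]
Stabilize $J_g$ to have $\tb=1$ and rotation number $2g-2$. This makes $X_0(J_g)$ a Stein domain, and the adjunction inequality \cite{LM98} gives $g^0_{sh}(J_g)\ge g$. So $g^0_{sh}(J_g)=g$. The $0$-shake genus is invariant under concordance \cite{CR16} and depends only on the $0$-trace. Therefore every knot that Theorem \ref{thm:class} produces from $J_g$ has $0$-shake genus $g$. Part (2) of that theorem gives Corollary \ref{cor:shake}, and part (3) with $g=1$ gives Corollary \ref{cor:s}.
\end{proof}

\section{Bijective maps on $\sC$ which change slice genus arbitrarily}

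A dualizable pattern $Q$ induces a bijection of $\sC$, whose inverse is again induced by a pattern, namely the reversed mirror image of $Q^*$. This is \cite[Proposition 2.4]{GM95} and \cite[Theorem 1.12]{MP18}.

\begin{proof}[Proof of Corollary \ref{cor:sat}]
Suppose first that $g\le m$. Carry out the proof of Theorem \ref{thm:class} with $J=J_g$, and choose $l$ with $g_4(K'_l)=m$. The pair $(B\#J_0,\,G_l\#C_l)$ is admissible, and with the framing $t$ it defines a dualizable pattern $Q$ satisfying
\[ Q(K)=P_l(J_0\#K)\#C_l \]
for all knots $K$. Then $Q(U)$ is slice, $Q$ is bijective on $\sC$, and $Q(J_g)=K'_l$. If $g>m$, exchange $g$ and $m$ and use the inverse pattern.
\end{proof}

\section{Appendix}

Here we prove Proposition \ref{prop:torsion}. Let $E_i$ be the flat tangle with a cup and a cap joining strands $i$ and $i+1$. We will show that for $N>2d+2$ the saddles $\one\to E_i$ induce an injection
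\begin{equation}\label{eq:inject}
H^d(\widehat{\sF_N})\longrightarrow\bigoplus_{i=1}^{N-1}H^d\big(\widehat{E_i\otimes\sF_N}\big).
\end{equation}
This extends, in a weak form, Ren's result that a saddle induces an isomorphism in certain extremal bidegrees \cite[Theorem 2.1]{Ren23}. The tool is the complex
\[ \sS=(\one\to E_1)\otimes(\one\to E_2)\otimes\dots\otimes(\one\to E_{N-1}), \]
with its first term in degree $0$. It is the unnormalized cube of resolutions of the braid $\sigma_1\cdots\sigma_{N-1}$.

\begin{lem}\label{lem:conn}
If $N>2d+2$ then $H^d(\widehat{\sS\otimes\sF_N})=0$.
\end{lem}

\begin{proof}
Let $Y=Y_1\otimes Y_2$ be a flat tangle of through-degree $w$, so that $Y_1$ has $(N-w)/2$ cups. In the braid, one strand passes over all the others, and it ends in an outermost position. At most one cup of $Y_1$ meets this strand. Starting from the innermost, each of the other cups can be pulled under it by a Reidemeister II move, which raises degrees by one. So $\sS\otimes Y$ is equivalent to a complex supported in degrees at least $(N-w)/2-1$. By Lemma \ref{lem:degree}, $\sS\otimes\sF_N$ is equivalent to a complex supported in degrees at least
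\[ \min_w\big(w^2/2+(N-w)/2-1\big)\ge N/2-1.\qedhere \]
\end{proof}

Let $\mathcal A$ be Bar-Natan's category of the annulus over $\Lambda$, restricted to closed $1$-manifolds with an even number of essential circles. Fix a radial arc, the \emph{seam}. Given an object $Z$ transverse to the seam, insert a left-handed full twist along the seam, and let $\cF(Z)$ be the homology of the resulting link. To orient this link, color the complement of $Z$ in checkerboard fashion with the outer region white, and keep the black regions on the left. The strands through the twist then alternate.

The next lemma is the cabling functor of \cite{GLW18,HRW22}. Since we work over $\Lambda$, we explain how to fix the signs.

\begin{lem}\label{lem:functor}
The assignment $\cF$ extends to a $\Lambda$-linear functor on $\mathcal A$, under which a saddle away from the seam induces the usual saddle map.
\end{lem}

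\begin{proof}
A cobordism is presented by a movie consisting of Morse moves and dots away from the seam, isotopies transverse to the seam, and moves in which a cup or cap crosses the seam. After the twist is inserted, a move of the last kind becomes a sequence of Reidemeister moves. Isotopic cobordisms in the thickened annulus give isotopic link cobordisms, so the induced maps are well defined up to sign \cite{BN05}.

Invert $h$, and let $\fs_Z$ be the canonical generator of the checkerboard orientation. Normalize it so that its Seifert circles are labeled by idempotents, with $(y+h)/2h$ on every arc away from the twist. Call a map \emph{positive} if the coefficient of $\fs_{Z'}$ in the image of $\fs_Z$ is a positive rational multiple of a power of $h$. Births, deaths, saddles and dots are positive, by the formulas of the Frobenius algebra. Reidemeister moves send canonical generators to nonzero multiples of canonical generators \cite{Ras10}. We may therefore choose the sign of each seam crossing map to make it positive.

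If a movie has no closed components, then only the checkerboard orientation of the surface contributes to the coefficient in question, so the movie induces a positive map. Two movies of isotopic cobordisms are related by local movie moves, none of which involves a closed surface. The two sides of such a move agree up to sign and are both positive, so they agree.

Finally, a dot carried through the full twist passes an even number of crossings, so its action on homology is unchanged. The local relations of $\mathcal A$ can be applied away from the seam, where they hold on the chain level.
\end{proof}

\begin{lem}\label{lem:two}
In the idempotent completion of $\mathcal A$, the annular closure of $\sS$ is homotopy equivalent to a complex supported in degrees $0$ and $1$.
\end{lem}

\begin{proof}
After delooping, every object is a sum of shifted collections of essential circles. By neck cutting, the morphisms between such collections are spanned over $\Lambda$ by disjoint unions of dotted essential annuli. They therefore have non-positive degree, and those of degree zero form the Temperley--Lieb category with loop value $2$. This category is semisimple over $\bQ$. The annular Khovanov functor is faithful on it and kills all morphisms of negative degree. By Gaussian elimination, any bounded complex is thus equivalent to one supported in the homological degrees where its rational annular Khovanov homology is nonzero.

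The annular Khovanov homology of the closure of $\sigma_1\cdots\sigma_{N-1}$ is known \cite{GLW18}; see also \cite[Theorems 4.28 and 5.1]{GW19}. As a representation of $\mathfrak{sl}_2$, it consists of the irreducible of highest weight $N$ in degree $0$ and the irreducible of highest weight $N-2$ in degree $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torsion}]
Filter $\widehat{\sS\otimes\sF_N}$ by the homological degree in $\sS$. The first page of the resulting spectral sequence, with its differential, is $\cF$ applied to the annular closure of $\sS$. By Lemmas \ref{lem:functor} and \ref{lem:two}, the second page vanishes outside columns $0$ and $1$, so the spectral sequence degenerates there. The entry in column $0$ and degree $d$ is the kernel of \eqref{eq:inject}. This kernel is therefore a quotient of $H^d(\widehat{\sS\otimes\sF_N})$, which vanishes for $N>2d+2$ by Lemma \ref{lem:conn}.

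The closure of $E_i\otimes\sF_N$ is the split union of an unknot with the closure of $\sF_{N-2}$. So the target of \eqref{eq:inject} is a direct sum of shifted copies of $H^d(\widehat{\sF_{N-2}})$. For $N>2d+2$, any power of $h$ which annihilates the torsion in degree $d$ for $N-2$ strands does so for $N$ strands as well. It suffices to choose $\beta(d)$ to work for the finitely many even $N\le2d+2$. This is possible because the modules are graded and finitely generated.
\end{proof}

\end{document}
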